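\documentclass[11pt]{amsart}

\usepackage[text={450pt,660pt},centering]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\numberwithin{equation}{section}
\numberwithin{proposition}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cu}{\square}
\newcommand{\ab}{\overline{a}}
\renewcommand{\a}{\mathbf{a}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Rg}{\mathcal{R}}
\newcommand{\nl}[2]{\left\| #1 \right\|_{\underline{L}^2(#2)}}
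\newcommand{\fl}[1]{\lfloor #1 \rfloor}

\begin{document}

\title[Two-dimensional random-field random surfaces]{The scaling limit of two-dimensional random-field random surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional random surfaces in a quenched, independent external field. This is the critical dimension of the model: the gradient of the surface diverges logarithmically with the size of the system, and there is no translation-covariant gradient Gibbs measure. Earlier work determined the order of magnitude of the height.

We identify the scaling limit. The interaction may be any bounded perturbation of a uniformly convex potential, the heights may be real or integer, and the temperature and the strength of the field are arbitrary. In a box of size $L$, the surface divided by $L$ is asymptotic to a deterministic multiple of the continuum membrane model. The multiple is read off a parabolic Monge--Amp\`ere equation at time $\ln L$, and depends neither on the temperature, nor on the bounded perturbation, nor on the integer constraint. It converges if the potential is asymptotically quadratic, but there are uniformly convex potentials for which it oscillates and no scaling limit exists. This answers, in dimension two, a question of Dario, Harel and Peled.
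\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Description of the model and main results}
An effective interface model describes the boundary between two phases by a height function on a lattice, with an energy which penalizes height differences between neighbors. This article concerns the macroscopic shape of such an interface over $\Z^2$ when each site is pushed up or down by an independent random force.

Let $\Lambda_L:=\{-L,\dots,L\}^2$ and let $E_L$ be the set of edges with at least one endpoint in $\Lambda_L$. Edges are oriented in the direction of increasing coordinates, and $\nabla\phi(e):=\phi(y)-\phi(x)$ for $e=(x,y)$. The heights belong to $\Sp=\R$ or to $\Sp=\Z$, equipped with the Lebesgue or the counting measure. For a field $\eta$, an intensity $\lambda>0$ and a surface $\phi:\Z^2\to\Sp$ vanishing outside $\Lambda_L$, we set
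\begin{equation}\label{e.model}
H^\eta_L(\phi):=\sum_{e\in E_L}(V+W_e)(\nabla\phi(e))-\lambda\sum_{x\in\Lambda_L}\eta(x)\phi(x),
\qquad
\mu^\eta_L(d\phi):=\frac{e^{-H_L^\eta(\phi)}}{Z_L^\eta}\prod_{x\in\Lambda_L}d\phi(x).
\end{equation}
We write $\langle\cdot\rangle_{\mu_L^\eta}$ for the thermal expectation, and $\P,\E$ for the law of the field and its expectation. The following assumptions are in force throughout.
\begin{enumerate}[label=(A\arabic*)]
\item The function $V$ is even and $C^2$, with $V(0)=0$ and $0<c_-\le V''\le c_+<\infty$.
\item The functions $W_e:\R\to\R$ are deterministic and measurable, and $|W_e|\le c_0<\infty$.
\item The variables $\eta(x)$ are i.i.d.\ and symmetric, with unit variance and finite fourth moment.
\end{enumerate}
No parameter is assumed to be small. In particular, every continuous even potential which satisfies the bounds of (A1) outside a compact set is of the form $V+W$, with other constants $c_\pm$.

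When $\Sp=\R$, $V(t)=t^2/2$ and $W=0$, the mean of $\mu_L^\eta$ is $\lambda G\eta$, where $G$ is the inverse of the discrete Laplacian $-\Delta$ in $\Lambda_L$ with Dirichlet boundary condition. The rescaled function $L^{-1}G\eta(\fl{L\,\cdot})$ converges in law to the \emph{continuum membrane model}
\[
\mathfrak h:=\sum_{m_1,m_2\ge1}\frac{4\,\xi_m}{\pi^2|m|^2}\,\mathsf e_m ,
\]
where the $\mathsf e_m$ are the normalized Dirichlet eigenfunctions of $(-1,1)^2$ and the $\xi_m$ are independent standard Gaussian variables. Whether the membrane model is also the scaling limit for other potentials is a question raised in \cite[Section 7]{DHP} and again in \cite[Section 1.1]{D}.

Two dimensions are critical for this question. Each dyadic scale of the field changes the slope of the surface by an amount of order one, so that the gradient is of order $\sqrt{\ln L}$ and the height is of order $L$ \cite{DHP}. There is no translation-covariant gradient Gibbs measure with integrable flux \cite{EK}, hence no stationary state around which to linearize, and no surface tension \cite{CK12}. We show that the role of the surface tension is taken by the solution of the parabolic Monge--Amp\`ere equation
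\begin{equation}\label{e.flow}
\partial_t\sigma=-\frac{\lambda^2}{4\pi\sqrt{\det D^2\sigma}}\quad\text{in }(0,\infty)\times\R^2,
\qquad \sigma(0,p)=V(p_1)+V(p_2).
\end{equation}
Here $p$ is a slope, $t$ is the logarithm of a length, and $D$ denotes differentiation in $p$. The equation has a unique solution with $c_-I\le D^2\sigma\le c_+I$ (Proposition~\ref{p.flow}), and $D^2\sigma(t,0)$ is a multiple of the identity. We define the \emph{effective stiffness} $\ab_L\in[c_-,c_+]$ by
\[
D^2\sigma(T,0)=\ab_L\,I,\qquad T:=\lceil\ln L\rceil .
\]
Finally, let $\phi_L(y):=L^{-1}\phi(\fl{Ly})$ for $y\in(-1,1)^2$, where $\phi$ is sampled from the annealed measure $\E\mu_L^\eta$.

\begin{theorem}[Scaling limit in dimension two]\label{t.main}
Assume \textup{(A1)--(A3)}, let $\lambda>0$ and let $\Sp\in\{\R,\Z\}$. The following properties hold as $L\to\infty$.
\begin{itemize}
\item \textit{Linearization:} One has
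\begin{equation}\label{e.main}
\frac1{L^4}\,\E\Bigg[\Big\langle\sum_{x\in\Lambda_L}\Big|\phi(x)-\frac{\lambda}{\ab_L}G\eta(x)\Big|^2\Big\rangle_{\mu_L^\eta}\Bigg]\longrightarrow0 .
\end{equation}
\item \textit{Quenched concentration:} There is a constant $c>0$ such that, for each $\tau\in(0,1]$, with $\P$-probability tending to one,
\begin{equation}\label{e.conc}
\mu_L^\eta\Bigg(\sum_{x\in\Lambda_L}\Big|\phi(x)-\frac{\lambda}{\ab_L}G\eta(x)\Big|^2\ge\tau^2L^4\Bigg)\le e^{-c\tau^2L^2}.
\end{equation}
\item \textit{Convergence to the membrane model:} The function $\lambda^{-1}\ab_L\,\phi_L$ converges in law to $\mathfrak h$ in $L^2((-1,1)^2)$.
\end{itemize}
\end{theorem}

The stiffness involves neither $W$ nor $\Sp$. Introducing an inverse temperature $\beta$ multiplies $V,W,\lambda$ and $\sigma$ by $\beta$, so that $\lambda/\ab_L$ is also independent of the temperature.

By Theorem~\ref{t.main}, the sequence $\phi_L$ converges in law if and only if $\ab_L$ converges. The second theorem shows that both alternatives occur.

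\begin{theorem}[Existence and non-existence of the limit]\label{t.stiff}
Under the assumptions of Theorem~\ref{t.main}, the following holds.
\begin{itemize}
\item \textit{Asymptotically quadratic potentials:} If $V(t)/t^2\to a/2$ as $t\to\infty$, then $\ab_L\to a$ and $\phi_L$ converges in law to $(\lambda/a)\,\mathfrak h$.
\item \textit{A potential without scaling limit:} If $V''(t)=2+\sin\ln\ln(e+t^2)$, then $\ab_L-V''(\sqrt{\ln L})\to0$, and the subsequential limits in law of $\phi_L$ are exactly the fields $(\lambda/a)\,\mathfrak h$ with $a\in[1,3]$.
\end{itemize}
\end{theorem}

We mention two examples. The first is the integer-valued Gaussian free field in a random field, with Hamiltonian $\frac12\sum|\nabla\phi|^2-\lambda\sum\eta\phi$ and inverse temperature $\beta$. By \cite[Theorem 4]{DHP}, its mean square height divided by $L^2$ lies between $ce^{-1/(c\lambda^2)}$ and $C(1+\lambda^2+\beta^{-1})$. Our results show that $\phi_L\to\lambda\mathfrak h$ and that
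\[
\lim_{L\to\infty}\frac1{L^2|\Lambda_L|}\sum_{x\in\Lambda_L}\E\big[\langle\phi(x)^2\rangle\big]=\frac{4\lambda^2}{\pi^4}\sum_{m_1,m_2\ge1}\frac1{|m|^4}
\]
for all $\beta,\lambda>0$. The roughening transition of the pure model thus leaves no trace on the scaling limit, however weak the field. The second example is the potential $-\ln\big(qe^{-\kappa t^2/2}+(1-q)e^{-\kappa't^2/2}\big)$, with $\kappa'<\kappa$ and $0<q<1$, for which the pure model can have coexisting phases \cite{BK}. In a random field, the limit is always $(\lambda/\kappa')\,\mathfrak h$.

Our proof gives no rate in \eqref{e.main}. It does not cover potentials whose growth is not quadratic, and it shows only that the thermal fluctuations are $o(L)$.

\subsection{Related results}

\subsubsection{Random surfaces without disorder}
For uniformly convex potentials and $\eta=0$, the scaling limit is a Gaussian free field \cite{NS,GOS}. Without convexity, scaling limits are known in perturbative regimes and for potentials with a suitable structure; see \cite{BS}, the recent work \cite{BCS} and the references there. The two-dimensional integer-valued Gaussian free field is localized at low temperature and delocalized at high temperature \cite{FS}, and a scaling limit in the latter regime was obtained in \cite{BPR}.

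\subsubsection{Disordered random surfaces}
In dimensions $d\ge3$, Cotar and K\"ulske proved existence and uniqueness of translation-covariant gradient Gibbs measures for uniformly convex potentials \cite{CK12,CK15}. Dario \cite{D} proved that the finite-volume measures converge, for the gradient when $d\ge4$ and for the height when $d\ge5$. The order of the fluctuations in every dimension is due to Dario, Harel and Peled \cite{DHP}. In one dimension, Chalhoub, Dario, Faipeur and Le Ny \cite{CDFL} identified the limit law of the height of the disordered discrete Gaussian chain by comparing it with the real-valued ground state. We also compare with a real-valued ground state. In two dimensions, however, the direct energy comparison bounds the distance between the two surfaces only by $O(L)$, which is the size of the surface itself.

\subsubsection{The Monge--Amp\`ere flow}
The appearance of such a flow in a planar variational problem with white noise is not new. Armegioiu, Goldman, Grotto and Trevisan \cite{AGGT} obtained the exact asymptotics of the two-dimensional random matching cost by identifying a leading-order energy with the value of a martingale problem, which is characterized by a parabolic Monge--Amp\`ere flow. The martingale of Section~\ref{s.multi} is a quantitative lattice counterpart of that picture. Related scale-by-scale constructions are used for other critical problems in \cite{CMOW,DG}.

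Energy asymptotics describe the gradient up to an error $o(\sqrt{\ln L})$, whereas the rescaled height depends on averages of the gradient which are of order one. The contribution of this article is to reach the precision $o(1)$ on these averages, and to do so without convexity.

\subsection{Strategy of the proofs}
Let $u=u^\eta$ be the real-valued ground state for the convex potential $V$ alone. We prove separately that $u$ is close to $(\lambda/\ab_L)G\eta$ and that $\phi$ is close to $u$.

\subsubsection{Most scales are linear}
We reveal the field from low to high frequencies and use \eqref{e.flow} to approximate $\nabla u$ by a martingale, with a mean square error $C\ln T$. This error diverges, so it says nothing about a given scale. But it is shared between order $\sqrt T$ scales below $L$ on which the stiffness is essentially $\ab_L$. On most of these scales, the local averages of
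\begin{equation}\label{e.Xi}
\Xi^\eta:=V'(\nabla u^\eta)-\ab_L\nabla u^\eta
\end{equation}
therefore hardly change from one scale to the next. The field $\Xi^\eta$ is an analogue of the homogenization commutator of \cite{DGO}.

\subsubsection{Tilting the ground state}
In two dimensions, the slope of $u$ on a square of any size can be changed by order one through a modification of the field around the square which has bounded entropy cost. This is the scaling behind the Imry--Ma phenomenon \cite{IM,AW}. A property of probability close to one survives the modification, which on the other hand has little effect on averages over a much larger square. Hence any local quantity which hardly changes between scales is insensitive to the slope. We apply this principle to $\Xi^\eta$ and to the local free energy of $\mu_L^\eta$ relative to $u$. The latter is subadditive in the sense of \cite{DM}, so it too hardly changes on most scales, by a pigeonhole argument as in \cite{AS}.

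\subsubsection{Back to the macroscopic scale}
A function with bounded Dirichlet energy is nearly affine on most squares of most scales. We apply this first to the difference of two ground states, which solves a linear elliptic equation as in \cite{D,AFK}. On most squares this difference agrees with one of the tilts, and it follows that $u$ responds linearly to macroscopic changes of the field. We then apply it to $\phi-u$. The tilts show that a local slope $\xi$ of $\phi-u$ costs a free energy at least $c|\xi|^2$ per site, whatever $W$ and $\Sp$.

\subsection{Organisation of the article}
Section~\ref{s.prelim} collects notation and preliminary results. Section~\ref{s.multi} contains the martingale approximation, Section~\ref{s.free} studies the local free energy, and Section~\ref{s.tilt} constructs the tilts. The scaling limit of the ground state is obtained in Section~\ref{s.ground}, and the two theorems are proved in Section~\ref{s.proofs}. The appendices contain the proofs of two results stated in Section~\ref{s.prelim}.

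\subsection{Convention for constants}
The constants $C<\infty$ and $c>0$ may change at each occurrence. They depend only on $c_-,c_+,c_0,\lambda$ and the law of $\eta(0)$. Any further dependence is shown by a subscript. The integer $L$ is always taken large enough.

\section{Notation and preliminary results}\label{s.prelim}

\subsection{Notation}
We write $\Lambda:=\Lambda_L$ and $\ab:=\ab_L$. A function $f$ on edges is identified with the vector field $f_i(x):=f(x,x+e_i)$, $i=1,2$, and $V'$ acts on vectors coordinatewise. We set $\nabla_i^*f(x):=f(x-e_i)-f(x)$, and
\[
\nabla^*f:=\nabla_1^*f_1+\nabla_2^*f_2,\qquad \nabla^\perp g:=(-\nabla_2^*g,\nabla_1^*g).
\]
Thus $\nabla^*$ is the adjoint of $\nabla$, $\nabla^*\nabla=-\Delta$ and $\nabla^*\nabla^\perp=0$. For a finite set $S$, we let $E(S)$ be the set of edges with both endpoints in $S$, $(f)_S$ the average of $f$ over $S$, and $\nl{f}{S}^2:=(|f|^2)_S$. The norm of $\ell^2(\Z^2)$ is $\|\cdot\|$, and
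\[
\|g\|_{-1}^2:=\sum_{x,y\in\Lambda}g(x)G(x,y)g(y)=\sup\Big\{\Big(\sum g\varphi\Big)^2:\ \varphi=0\text{ outside }\Lambda,\ \|\nabla\varphi\|\le1\Big\}.
\]
We recall that $0\le G(x,y)\le C\ln L$ and that $\|g\|_{-1}\le CL\|g\|$.

Let $\D_j$ be the partition of $\Z^2$ into the dyadic squares $2^jz+\{0,\dots,2^j-1\}^2$, and let $\cu_j(x)\in\D_j$ be the square containing $x$. The side length of a square $\cu$ is always denoted by $\ell$, the concentric square of side $r\ell$ by $r\cu$, and the set of vertices of $\cu$ with a neighbor outside $\cu$ by $\partial^-\cu$. We work with the two sets of scales
\[
\J:=\big\{j: Le^{-\frac34\sqrt T}\le2^j\le Le^{-\frac14\sqrt T}\big\},\qquad
\J^+:=\big\{j: Le^{-\frac78\sqrt T}\le2^j\le Le^{-\frac18\sqrt T}\big\}.
\]
Note that $|\J|\ge c\sqrt T$. We let $\Lambda'$ be the union of the squares of $\D_{\max\J^+}$ contained in $\Lambda$, so that $|\Lambda\setminus\Lambda'|=o(L^2)$.

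\subsection{Preliminary results}

\subsubsection{The flow}
For a positive definite matrix $A$, set
\begin{equation}\label{e.F}
F(A):=-\frac{\lambda^2}{4\pi\sqrt{\det A}}=-\frac{\lambda^2}{8\pi^2}\int_{S^1}\frac{d\theta}{\theta\cdot A\theta},
\qquad
\Sigma(A):=\frac{\lambda^2}{4\pi^2}\int_{S^1}\frac{\theta\otimes\theta}{(\theta\cdot A\theta)^2}\,d\theta .
\end{equation}
The function $F$ is concave, and its derivative is the positive definite matrix $\frac12\Sigma(A)$. The next statement is proved in Appendix~\ref{a.flow}.

\begin{proposition}\label{p.flow}
Equation \eqref{e.flow} has a unique solution which is continuous for $t\ge0$, smooth for $t>0$, and satisfies $c_-I\le D^2\sigma\le c_+I$. Whenever $2j+k\ge2$,
\begin{equation}\label{e.deriv}
|\partial_t^jD^k\sigma(t,p)|\le C_{j,k}\,t^{1-j-k/2}.
\end{equation}
\end{proposition}

By uniqueness, $\sigma(t,\cdot)$ has the symmetries of the square. Hence $D\sigma(t,0)=0$ and $D^2\sigma(t,0)$ is scalar. Differentiating \eqref{e.flow} gives
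\begin{equation}\label{e.dflow}
\partial_tD\sigma=\tfrac12\sum_{i,k}\Sigma_{ik}(D^2\sigma)\,\partial_i\partial_kD\sigma .
\end{equation}

\subsubsection{The convex ground state}
For any field $\eta$, let $u^\eta:\Z^2\to\R$ be the minimizer of $\sum V(\nabla u)-\lambda\sum\eta u$ among the functions vanishing outside $\Lambda$. It is characterized by
\begin{equation}\label{e.EL}
\nabla^*V'(\nabla u^\eta)=\lambda\eta\quad\text{in }\Lambda,
\end{equation}
and $u^{-\eta}=-u^\eta$. For any two functions $v,v'$, one has $V'(\nabla v')-V'(\nabla v)=\a\nabla(v'-v)$ for some edge weights $\a$ with values in $[c_-,c_+]$. If $G_\a$ denotes the inverse of $\nabla^*\a\nabla$ in $\Lambda$ with Dirichlet boundary condition, it follows that
\begin{equation}\label{e.lip}
u^{\eta'}-u^\eta=\lambda G_\a(\eta'-\eta),\qquad \|\nabla(u^{\eta'}-u^\eta)\|+\|\Xi^{\eta'}-\Xi^\eta\|\le C\|\eta'-\eta\|_{-1}.
\end{equation}
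We use two standard estimates for such weights. The first is the Caccioppoli inequality: if $\nabla^*\a\nabla y=f$ in $3\cu$, then
\begin{equation}\label{e.cacc}
\nl{\nabla y}{\cu}\le C\ell^{-1}\inf_{s\in\R}\nl{y-s}{3\cu}+C\ell\nl{f}{3\cu}.
\end{equation}
The second is proved in Appendix~\ref{a.green}.

\begin{lemma}\label{l.green}
There is an exponent $\alpha>0$ such that $\|G_\a(\cdot,z)-G_\a(\cdot,z')\|\le CL\,(|z-z'|/L)^\alpha$ for all $z,z'\in\Lambda$ and all weights $\a$ with values in $[c_-,c_+]$.
\end{lemma}

\subsubsection{Approximation by affine functions}
Set $\beta_\cu(w):=\ell^{-1}\inf_{\xi,s}\nl{w-\xi\cdot x-s}{3\cu}$. Every finitely supported function $w$ satisfies the following elementary case of Dorronsoro's inequality \cite{Dor}:
\begin{equation}\label{e.dor}
\sum_{j\ge0}\sum_{\cu\in\D_j}|\cu|\,\beta_\cu(w)^2\le C\|\nabla w\|^2 .
\end{equation}
Indeed, split $w$ into the frequencies $|k|\le1/\ell$ and $|k|>1/\ell$, and apply the second-order Poincar\'e inequality to the first part. This bounds the inner sum by $C\int\min(\ell|k|,(\ell|k|)^{-1})^2|k|^2|\widehat w(k)|^2dk$, and it remains to sum over $\ell=2^j$.

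\subsubsection{Couplings of the random field}
The first lemma replaces the Cameron--Martin theorem.

\begin{lemma}\label{l.CM}
Let $m:=\E|\eta(0)|$ and let $h:\Lambda\to[-m,m]$. There is a field $\widetilde\eta$, coupled with $\eta$ and equal to $\eta$ wherever $h=0$, such that, for every measurable set $\mathcal A$,
\[
\P(\widetilde\eta\in\mathcal A)\le e^{C\|h\|^2}\,\P(\eta\in\mathcal A)^{1/2}
\qquad\text{and}\qquad
\E\|\widetilde\eta-\eta-h\|_{-1}^2\le C\ln L\sum_x|h(x)| .
\]
\end{lemma}

\begin{proof}
Independently at each site, let $\widetilde\eta(x):=\operatorname{sign}(h(x))|\eta(x)|$ with probability $|h(x)|/m$, and $\widetilde\eta(x):=\eta(x)$ otherwise. By symmetry, the law of $\widetilde\eta$ has density $\prod_x(1+h(x)\operatorname{sign}(\eta(x))/m)$ with respect to $\P$. The second moment of this density is at most $e^{\|h\|^2/m^2}$, which gives the first bound. The variables $\widetilde\eta(x)-\eta(x)-h(x)$ are independent and centered, with variance at most $C|h(x)|$, which gives the second.
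\end{proof}

\begin{lemma}\label{l.gauss}
The field $\eta$ can be coupled with a field $(\gamma(x))_{x\in\Z^2}$ of independent standard Gaussian variables so that $\E\|\eta-\gamma\|_{-1}^2\le CL^2\ln T$.
\end{lemma}

\begin{proof}
By \cite[Theorem 4.1]{Rio}, a sum of $n$ i.i.d.\ centered variables with unit variance and finite fourth moment is within quadratic Wasserstein distance $C$ of $\mathcal N(0,n)$. Partition $\Lambda$ into rectangles $B$ with sides between $T$ and $2T$, and couple the two fields independently in each rectangle so that $\E[(\sum_B(\eta-\gamma))^2]\le C$. Let $\Pi$ be the operator which averages over the rectangles. Then $\E\|\Pi(\eta-\gamma)\|_{-1}^2\le CL^2T^{-2}\ln L\le CL^2$.

Next, $\|\eta-\Pi\eta\|_{-1}^2$ is at most the sum over $B$ of the quadratic forms of the inverse Neumann Laplacian of $B$, evaluated at $\eta-(\eta)_B$. The expectation of each form is the trace of this operator, which is at most $C|B|\ln T$. The same bound holds for $\gamma$.
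\end{proof}

\section{A multiscale approximation of the ground state}\label{s.multi}

This section contains the only use of the flow. We recall the definition \eqref{e.Xi} of $\Xi^\eta$.

\begin{proposition}\label{p.multi}
One has
\[
\sum_{j\,:\,j,j+1\in\J^+}\frac1{|\Lambda'|}\sum_{x\in\Lambda'}\E\Big[\big|(\Xi^\eta)_{\cu_j(x)}-(\Xi^\eta)_{\cu_{j+1}(x)}\big|^2\Big]\le C\ln T .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: Construction of the martingale.} Let $\gamma$ be given by Lemma~\ref{l.gauss}. For $1\le n\le T-1$, let $\gamma_n$ be its Fourier projection on $\{e^{-n-1}<|k|\le e^{-n}\}$. Let $\gamma_{\rm hi}$ and $\gamma_{\rm lo}$ be its projections on $\{|k|>e^{-1}\}$ and $\{|k|\le e^{-T}\}$. These stationary Gaussian fields are independent. Let $\mathcal F_n$ be the $\sigma$-algebra generated by $\gamma_n,\dots,\gamma_{T-1}$.

The symbol of $\nabla$ is $\zeta(k):=(e^{ik_1}-1,e^{ik_2}-1)$. For a positive definite matrix $A$, the vector $A\zeta/(\overline\zeta\cdot A\zeta)-\zeta/|\zeta|^2$ is annihilated by $\overline\zeta\,\cdot$, so it equals $m(k;A)(-\overline\zeta_2,\overline\zeta_1)$ for a scalar $m(k;A)$. Let $\Gamma_n(\cdot\,;A)$ and $\Psi_n(\cdot\,;A)$ be the real fields obtained by applying the multipliers $\lambda/(\overline\zeta\cdot A\zeta)$ and $\lambda m(k;A)$ to $\gamma_n$, and let $g_n^0:=\Gamma_n(\cdot\,;I)$. Then
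\begin{equation}\label{e.stream}
\nabla^*\nabla g_n^0=\lambda\gamma_n,\qquad A\nabla\Gamma_n(\cdot\,;A)=\nabla g_n^0+\nabla^\perp\Psi_n(\cdot\,;A).
\end{equation}
For $A$ between $c_-I$ and $c_+I$, both multipliers and their derivatives in $A$ are bounded by $C|k|^{-2}$. Hence, for $\Theta\in\{\Gamma_n,\Psi_n\}$, for $i\in\{0,1,2\}$ and for two such matrices $A,A'$,
\begin{equation}\label{e.size}
\E|\nabla^i\Theta(x;A)|^2\le Ce^{2n(1-i)},\qquad
\E|\nabla^i\Theta(x;A)-\nabla^i\Theta(x;A')|^2\le Ce^{2n(1-i)}|A-A'|^2 .
\end{equation}
The first bound also holds for $g_n^0$. Since $\zeta(k)=ik+O(|k|^2)$, an integration in polar coordinates shows that $\nabla\Gamma_n(x;A)$ has covariance $\Sigma(A)+O(e^{-n})$.

We define stationary fields $P_n,Q_n,A_n$ by downward induction, starting from $P_T:=0$:
\begin{gather*}
Q_n(x):=D\sigma(n,P_n(x)),\qquad A_n(x):=D^2\sigma(n,P_n(x)),\\
P_n:=P_{n+1}+X_n,\qquad X_n(x):=\nabla\Gamma_n(x;A)\big|_{A=A_{n+1}(x)} .
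\end{gather*}
Conditionally on $\mathcal F_{n+1}$, the vector $X_n(x)$ is centered and Gaussian, with covariance $\Sigma(A_{n+1}(x))+O(e^{-n})$.

\smallskip
\emph{Step 2: Spatial regularity.} Let $d_n:=\E|P_n(e_i)-P_n(0)|^2$, with $i\in\{1,2\}$ fixed. By \eqref{e.deriv}, we have $\E|A_{n+1}(e_i)-A_{n+1}(0)|^2\le Cd_{n+1}/n$. The orthogonality of martingale increments and \eqref{e.size} then give
\[
d_n\le(1+C/n)\,d_{n+1}+Ce^{-2n}.
\]
As $d_T=0$, this implies $d_n\le C\sum_{m\ge n}(m/n)^Ce^{-2m}\le Ce^{-2n}$, and therefore
\begin{equation}\label{e.Areg}
\E|A_{n+1}(e_i)-A_{n+1}(0)|^2\le Ce^{-2n}/n .
\end{equation}
Set $g_n(x):=\Gamma_n(x;A_{n+1}(x))$ and $s_n(x):=\Psi_n(x;A_{n+1}(x))$, and define $\rho_n,\rho_n'$ by
\[
X_n=\nabla g_n+\rho_n,\qquad A_{n+1}X_n=\nabla g_n^0+\nabla^\perp s_n+\rho_n' .
\]
By \eqref{e.stream}, each coordinate of $\rho_n(x)$ or $\rho_n'(x)$ is, up to sign, of the form $\Theta(y;A_{n+1}(x))-\Theta(y;A_{n+1}(y))$ with $y$ a neighbor of $x$. These terms are centered given $\mathcal F_{n+1}$. By \eqref{e.size} and \eqref{e.Areg}, their second moment is at most $C/n$.

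\smallskip
\emph{Step 3: The flux.} Let $\rho_n'':=Q_n-Q_{n+1}-A_{n+1}X_n$. Taylor's formula at $(n+1,P_{n+1})$ and \eqref{e.deriv} give
\[
\rho_n''=\tfrac12D^3\sigma[X_n,X_n]-\partial_tD\sigma+\tfrac16D^4\sigma[X_n,X_n,X_n]-\partial_tD^2\sigma\,X_n+O\big(n^{-3/2}(1+|X_n|^4)\big).
\]
Thus $\E|\rho_n''|^2\le C/n$. In the conditional expectation given $\mathcal F_{n+1}$, the odd terms vanish, and the first two terms cancel up to $O(e^{-n})$ by \eqref{e.dflow}. Hence $|\E[\rho_n''\mid\mathcal F_{n+1}]|\le Cn^{-3/2}$. Summing the increments, we obtain, for $1\le n\le T$,
\begin{equation}\label{e.PQ}
P_1=P_n+\nabla\sum_{m<n}g_m+\mathbf R_n,\qquad
Q_1=Q_n+\nabla\sum_{m<n}g_m^0+\nabla^\perp\sum_{m<n}s_m+\mathbf R_n',
\end{equation}
where $\mathbf R_n,\mathbf R_n'$ are stationary and $\E|\mathbf R_n(0)|^2+\E|\mathbf R_n'(0)|^2\le C\ln T$.

\smallskip
\emph{Step 4: Comparison with the ground state.} We use \eqref{e.PQ} with $n=T$, for which $P_T=Q_T=0$. Let $\chi_m$ be a cutoff function which vanishes outside $\Lambda$, equals one at distance at least $e^m$ from $\Lambda^c$, and satisfies $|\nabla\chi_m|\le Ce^{-m}$. Set $\widehat u:=\sum_{m<T}\chi_mg_m$. The fields $\nabla((1-\chi_m)g_m)$ are martingale increments with bounded second moment, and each is nonzero on at most $CLe^m$ vertices of $\Lambda_{L+1}$. Therefore
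\[
\E\sum_{\Lambda_{L+1}}|\nabla\widehat u-P_1|^2\le CL^2\ln T+C\sum_{m<T}Le^m\le CL^2\ln T .
\]
Integrating $|\partial_tD\sigma|\le Ct^{-1/2}$ over $(0,1)$ gives $|V'(P_1)-Q_1|\le C$. Moreover, by \eqref{e.stream} and \eqref{e.PQ},
\[
\nabla^*Q_1=\lambda(\gamma-\gamma_{\rm hi}-\gamma_{\rm lo})+\nabla^*\mathbf R_T' .
\]
The field $\gamma_{\rm hi}$ is the divergence of a stationary field with bounded variance, and $\E\gamma_{\rm lo}(0)^2\le CL^{-2}$. Hence $\E\|\gamma_{\rm hi}\|_{-1}^2+\E\|\gamma_{\rm lo}\|_{-1}^2\le CL^2$. Together with Lemma~\ref{l.gauss}, these bounds yield
\[
\E\|\nabla^*V'(\nabla\widehat u)-\lambda\eta\|_{-1}^2\le CL^2\ln T .
\]
Since $\widehat u$ is the ground state for the field $\lambda^{-1}\nabla^*V'(\nabla\widehat u)$, we deduce from \eqref{e.lip} that
\begin{equation}\label{e.approx}
\E\sum_{\Lambda}\Big(|\nabla u^\eta-P_1|^2+|V'(\nabla u^\eta)-Q_1|^2\Big)\le CL^2\ln T .
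\end{equation}

\smallskip
\emph{Step 5: Conclusion.} Take $n:=T-\lceil\sqrt T\rceil$. By \eqref{e.deriv}, we have $|D^2\sigma(n,p)-\ab I|\le CT^{-1/2}(1+|p|)$, and we recall that $D\sigma(n,0)=0$. Burkholder's inequality gives $\E|P_n|^4\le C(T-n)^2\le CT$. Consequently
\[
\E|Q_n-\ab P_n|^2\le CT^{-1}\,\E\big[(1+|P_n|)^4\big]\le C .
\]
Combining this with \eqref{e.PQ} and \eqref{e.approx}, we can write $\Xi^\eta=\mathbf R+\nabla g+\nabla^\perp s$ in $\Lambda$, where
\[
\E\sum_\Lambda|\mathbf R|^2\le CL^2\ln T,\qquad \sup_x\E\big[g(x)^2+s(x)^2\big]\le Ce^{2n}\le CL^2e^{-2\sqrt T}.
\]
The dyadic increments of $\mathbf R$ are orthogonal in $\ell^2(\Lambda')$, so they contribute at most $C\ln T$ to the sum in the statement. For $j\in\J^+$ and $\cu\in\D_j$, the average $(\nabla g+\nabla^\perp s)_\cu$ telescopes to a boundary sum. Its second moment is thus at most $CL^2e^{-2\sqrt T}\ell^{-2}\le Ce^{-\sqrt T/4}$, and these terms contribute at most $C$.
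\end{proof}

\section{The local free energy}\label{s.free}

The results of this section are deterministic. Let $b(t,s):=V(t)-V(s)-V'(s)(t-s)$. It satisfies
\begin{gather}
\tfrac{c_-}2(t-s)^2\le b(t,s)\le\tfrac{c_+}2(t-s)^2,\qquad|\partial_tb|+|\partial_sb|\le2c_+|t-s|,\label{e.b1}\\
b(t,s)=b(t,s')+b(s',s)+(V'(s')-V'(s))(t-s').\label{e.b2}
\end{gather}
For a function $v:\Z^2\to\R$ and a finite set of edges $E$, we define the energy of $\phi$ relative to $v$ by
\[
\En_E^v(\phi):=\sum_{e\in E}\Big(b(\nabla\phi(e),\nabla v(e))+W_e(\nabla\phi(e))\Big).
\]
By \eqref{e.EL}, the difference $H_L^\eta(\phi)-\En^{u^\eta}_{E_L}(\phi)$ does not depend on $\phi$. The local free energy of a dyadic square is
\begin{equation}\label{e.Phi}
\Phi_\cu(v):=-\frac1{|\cu|}\ln\int\exp\big(-\En^v_{E(\cu)}(\phi)\big)\,\mathbf 1_{\{\fl\phi=\fl v\text{ on }\partial^-\cu\}}\prod_{x\in\cu}d\phi(x).
\end{equation}
It is unchanged if an integer is added to $v$.

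Two facts allow us to treat $\Sp=\R$ and $\Sp=\Z$ together. First, the set $\{t\in\Sp:\fl t=n\}$ has measure one. Second, suppose that the edges of $E$ connect each vertex of a finite set $S$ to the complement of $S$, where $\phi$ is frozen. Integrating along a spanning forest, starting from the leaves, gives
\begin{equation}\label{e.forest}
\int\exp\Big(-\frac{c_-}4\sum_{e\in E}|\nabla(\phi-v)(e)|^2\Big)\prod_{x\in S}d\phi(x)\le C^{|S|}.
\end{equation}
Restricting \eqref{e.Phi} to $\fl\phi=\fl v$ on all of $\cu$ gives $\Phi_\cu(v)\le C$, and \eqref{e.forest} gives $\Phi_\cu(v)\ge-C$. By \eqref{e.b1} and \eqref{e.forest}, there is also a constant $M_0\le C$ such that the surfaces with
\begin{equation}\label{e.typical}
\sum_{E(\cu)}|\nabla(\phi-v)|^2\le M_0^2|\cu|
\end{equation}
contribute at least half of the integral in \eqref{e.Phi}.

\subsection{Dependence on the scale and on the reference function}

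\begin{lemma}\label{l.sub}
For every function $v$,
\[
\sum_{j\,:\,j,j+1\in\J^+}\frac1{|\Lambda'|}\sum_{x\in\Lambda'}\big|\Phi_{\cu_j(x)}(v)-\Phi_{\cu_{j+1}(x)}(v)\big|^2\le C .
\]
\end{lemma}

\begin{proof}
Let $f_j(x):=\Phi_{\cu_j(x)}(v)+C$, with $C$ chosen so that $0\le f_j\le2C$. In the integral for $\cu\in\D_{j+1}$, impose $\fl\phi=\fl v$ on the boundaries of the four subsquares. Each of the $C2^j$ edges between them has energy at most $C$, so $f_{j+1}\le(f_j)_\cu+C2^{-j}$ on $\cu$. Now write
\[
(f_j-f_{j+1})^2=f_j^2-f_{j+1}^2+2f_{j+1}(f_{j+1}-f_j).
\]
The last term has average at most $C2^{-j}$ over $\Lambda'$, and the first two telescope.
\end{proof}

\begin{lemma}\label{l.stab}
If $\nl{\nabla(v'-v)}{\cu}\le\theta$, then $|\Phi_\cu(v')-\Phi_\cu(v)|\le C(\theta+\ell^{-1})^{1/3}$.
\end{lemma}

\begin{proof}
Let $\delta:=(\theta+\ell^{-1})^{2/3}$, which we may assume to be small. After adding an integer to $v'$, the Poincar\'e inequality gives $\nl{v'-v}{\cu}\le C\theta\ell+1$. Let $\chi$ equal one on $\partial^-\cu$, vanish at distance more than $\delta\ell$ from it, and satisfy $|\nabla\chi|\le C/(\delta\ell)$. The integer-valued function $n:=\fl{\chi(\fl{v'}-\fl v)}$ is supported on at most $C\delta|\cu|$ vertices of $\cu$, and
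\[
\frac1{|\cu|}\sum_{E(\cu)}|\nabla n|^2\le C\Big(\frac{(\theta+\ell^{-1})^2}{\delta^2}+\delta\Big)\le C\delta .
\]
The map $\phi\mapsto\phi+n$ preserves the reference measure and sends the boundary condition of $v$ to that of $v'$. If $\phi$ satisfies \eqref{e.typical}, then \eqref{e.b1}, the Cauchy--Schwarz inequality and (A2) give
\[
\En^{v'}_{E(\cu)}(\phi+n)\le\En^v_{E(\cu)}(\phi)+C\sqrt\delta\,|\cu|.
\]
Hence $\Phi_\cu(v')\le\Phi_\cu(v)+C\sqrt\delta$, and the roles of $v$ and $v'$ can be exchanged.
\end{proof}

\subsection{The cost of following another solution}
The next lemma is proved by De Giorgi's slicing argument.

\begin{lemma}\label{l.glue}
For all $M\ge1$ and $\delta>0$, there are $\ep_0>0$ and $\ell_0<\infty$ with the following property. Let $\cu$ be a dyadic square with $\ell\ge\ell_0$, and let $u,v$ be functions such that $\nabla^*V'(\nabla v)=\nabla^*V'(\nabla u)$ in $\cu$ and $\nl{\nabla(v-u)}{\cu}\le M$. Let $\mathcal A$ be the set of $\phi:\cu\to\Sp$ such that
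\[
\sum_{E(\cu)}|\nabla(\phi-u)|^2\le M^2|\cu|\qquad\text{and}\qquad\nl{\phi-v}{\cu}\le\ep_0\ell .
\]
Then
\[
\int_{\mathcal A}e^{-\En^u_{E(\cu)}(\phi)}\prod_{x\in\cu}d\phi(x)\le\exp\Big(-|\cu|\big(\Phi_\cu(v)-\delta\big)-\frac{c_-}2\sum_{E(\frac12\cu)}|\nabla(v-u)|^2\Big).
\]
\end{lemma}

\begin{proof}
Let $N\ge8$ be an integer. Define concentric squares $\cu=B_0\supseteq B_1\supseteq\dots\supseteq B_N\supseteq\frac12\cu$ by removing a layer of width $\fl{\ell/N^2}$ at each step. Every $\phi\in\mathcal A$ belongs to one of the sets $\mathcal A_i\subseteq\mathcal A$, $1\le i\le N$, defined by
\[
\sum_{E(B_{i-1})\setminus E(B_i)}|\nabla(\phi-v)|^2\le4M^2|\cu|/N .
\]
Fix $i$ and $\phi\in\mathcal A_i$. Let $E^{\rm out}:=E(\cu)\setminus E(B_i)$, which has at most $C|\cu|/N$ edges. Let $\chi$ equal one on $B_i$, vanish on $\partial^-B_{i-1}$ and outside $B_{i-1}$, and satisfy $|\nabla\chi|\le CN^2/\ell$. Set $\phi^*:=v+\chi(\phi-v)$.

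Consider the surfaces $\phi':\cu\to\Sp$ with $\phi'=\phi$ on $B_i$ and $\fl{\phi'}=\fl{\phi^*}$ on $\cu\setminus B_i$. They form a set of measure one in the variables of $\cu\setminus B_i$, and they satisfy the boundary condition in \eqref{e.Phi}. For each of them,
\begin{equation}\label{e.out}
\sum_{E^{\rm out}}\Big(1+|\nabla(\phi^*-v)|^2+|\nabla(\phi'-v)|^2\Big)\le C\kappa|\cu|,\qquad\kappa:=\frac{M^2}N+N^4\ep_0^2 .
\end{equation}
In particular $\En^v_{E(\cu)}(\phi')\le\En^v_{E(B_i)}(\phi)+C\kappa|\cu|$.

The field $f:=V'(\nabla v)-V'(\nabla u)$ is divergence-free in $\cu$, and $\phi^*-v$ vanishes on $\partial^-\cu$. Hence $\sum_{E(\cu)}f\,\nabla(\phi^*-v)=0$. Since $\phi^*=\phi$ on $B_i$, it follows from \eqref{e.out} that
\[
\Big|\sum_{E(B_i)}f\,\nabla(\phi-v)\Big|=\Big|\sum_{E^{\rm out}}f\,\nabla(\phi^*-v)\Big|\le CM\sqrt\kappa\,|\cu| .
\]
The identity \eqref{e.b2}, with $s=\nabla u$ and $s'=\nabla v$, now gives
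\[
\En^u_{E(B_i)}(\phi)\ge\En^v_{E(\cu)}(\phi')+K,\qquad K:=\frac{c_-}2\sum_{E(\frac12\cu)}|\nabla(v-u)|^2-C(\kappa+M\sqrt\kappa)|\cu| .
\]
Let $\mathcal Z(\phi|_{B_i})$ be the integral in \eqref{e.Phi}, taken only over the variables of $\cu\setminus B_i$. Integrating the last inequality over $\phi'$ shows that, for $\phi\in\mathcal A_i$,
\[
e^{-\En^u_{E(\cu)}(\phi)}\le e^{-K}\,\mathcal Z(\phi|_{B_i})\,e^{-\En^u_{E^{\rm out}}(\phi)} .
\]
We integrate the right-hand side over all $\phi$. By \eqref{e.forest}, the variables of $\cu\setminus B_i$ contribute at most $e^{C|\cu|/N}$. Those of $B_i$ then contribute $e^{-|\cu|\Phi_\cu(v)}$. To conclude, sum over $i$ and choose $N$ large, then $\ep_0$ small, then $\ell_0$ large.
\end{proof}

\section{Tilting the ground state}\label{s.tilt}

In the rest of the article, we write $u:=u^\eta$.

\subsection{Good squares}
The constant $C_0\le C$ in the next definition is fixed in the proof of Proposition~\ref{p.good}.

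\begin{definition}\label{d.tilt}
Let $\ep\in(0,1)$, let $\xi\in\R^2$ and let $\cu$ be a dyadic square with $3\cu\subseteq\Lambda$. A function $v:\Z^2\to\R$ is an \emph{$(\ep,\xi)$-tilt} on $\cu$ if
\begin{enumerate}[label=(T\arabic*)]
\item $\nabla^*V'(\nabla v)=\lambda\eta$ in $3\cu$, and $\nl{\nabla(v-u)}{\cu}\le C_0(1+|\xi|)$;
\item $\inf_{s\in\R}\nl{v-u-\xi\cdot x-s}{3\cu}\le\ep\ell$;
\item $\big|(V'(\nabla v)-\ab\nabla v)_\cu-(\Xi^\eta)_\cu\big|\le\ep$;
\item $\Phi_\cu(v)\ge\Phi_\cu(u)-\ep$.
\end{enumerate}
The square is \emph{$\ep$-good} if it has an $(\ep,\xi)$-tilt for every $|\xi|\le1/\ep$. We let $\mathcal G_\ep$ be the set of fields $\eta$ such that, for at least half of the scales $j\in\J$, the $\ep$-good squares of $\D_j$ cover all but $\ep L^2$ vertices of $\Lambda$.
\end{definition}

\begin{proposition}\label{p.good}
For every $\ep\in(0,1)$, the set $\mathcal G_\ep$ contains an event whose probability tends to one as $L\to\infty$.
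\end{proposition}

\begin{proof}
\emph{Step 1: Oscillations between scales.} Fix a large integer $k$. For $j\in\J$ and $\cu\in\D_j$, let $\widehat\cu\in\D_{j+k}$ be the square containing $\cu$, and set
\[
\omega(\cu,\eta):=\max_{\cu'\in\D_{j-k},\ \cu'\subseteq\widehat\cu}\big|(\Xi^\eta)_{\cu'}-(\Xi^\eta)_{\widehat\cu}\big|+\big|\Phi_\cu(u^\eta)-\Phi_{\widehat\cu}(u^\eta)\big| .
\]
Let $p_\cu:=\P(\omega(\cu,\eta)>2^{-k})$. The maximum has $16^k$ terms, and each difference is a sum of at most $2k$ dyadic increments. Proposition~\ref{p.multi} and Lemma~\ref{l.sub} therefore imply
\begin{equation}\label{e.pcu}
\frac1{|\J|}\sum_{j\in\J}\frac1{|\Lambda'|}\sum_{\cu\in\D_j,\ \cu\subseteq\Lambda'}|\cu|\,p_\cu\le C_k\frac{\ln T}{\sqrt T}\underset{L\to\infty}{\longrightarrow}0 .
\end{equation}
We call $\cu$ \emph{admissible} if $\cu\subseteq\Lambda'$ and $\cu$ is at distance at least $2^{k/2}\ell$ from the complement of $\widehat\cu$. At each scale, the admissible squares cover all but a fraction $C2^{-k/2}+o(1)$ of $\Lambda$.

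\smallskip
\emph{Step 2: Modification of the field.} Fix $\xi\in\R^2$ and an admissible square $\cu$ with center $x_\cu$. Let $\chi$ be a smooth cutoff at scale $\ell$, equal to one on $4\cu$ and supported in $6\cu$. Set
\[
g(x):=\chi(x)\,\xi\cdot(x-x_\cu),\qquad h:=\lambda^{-1}\ab\,\nabla^*\nabla g .
\]
The function $h$ vanishes in $3\cu$ and outside $7\cu$, and it satisfies $|h|\le C|\xi|/\ell$ and $\|h\|_{-1}\le C|\xi|\ell$. In particular $\|h\|\le C|\xi|$, uniformly in $\ell$. Let $\widetilde\eta$ be given by Lemma~\ref{l.CM}, and consider the event
\begin{equation}\label{e.event}
\omega(\cu,\eta)\le2^{-k},\qquad\omega(\cu,\widetilde\eta)\le2^{-k},\qquad\|\widetilde\eta-\eta-h\|_{-1}\le2^{-k}\ell .
\end{equation}
By that lemma, the probability that \eqref{e.event} fails is at most
\begin{equation}\label{e.fail}
C_\xi\big(p_\cu^{1/2}+4^k\ell^{-1}\ln L\big).
\end{equation}

\smallskip
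\emph{Step 3: A deterministic implication.} We claim that, if $k$ is larger than some $k_0(\ep,\xi)$, then \eqref{e.event} implies that $v:=u^{\widetilde\eta}$ is an $(\ep/2,\xi)$-tilt on $\cu$.

Let $w:=v-u$ and $f:=\Xi^{\widetilde\eta}-\Xi^\eta$. By \eqref{e.lip},
\begin{equation}\label{e.wf}
\|\nabla w\|+\|f\|\le C(1+|\xi|)\ell .
\end{equation}
Since $\widetilde\eta=\eta$ in $3\cu$, this proves (T1); we take for $C_0$ twice the constant in \eqref{e.wf}. As $\widehat\cu$ has side $2^k\ell$, it also gives
\[
\nl{\nabla w}{\widehat\cu}+|(f)_{\widehat\cu}|\le C_\xi2^{-k}.
\]
Lemma~\ref{l.stab}, applied in $\widehat\cu$, and the two bounds on $\omega$ then yield $|\Phi_\cu(v)-\Phi_\cu(u)|\le C_\xi2^{-k/3}$, which proves (T4). The bounds on $\omega$ also yield
\begin{equation}\label{e.weak}
|(f)_{\cu'}|\le C_\xi2^{-k}\qquad\text{for all }\cu'\in\D_{j-k}\text{ with }\cu'\subseteq\widehat\cu ,
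\end{equation}
which proves (T3).

Suppose that (T2) fails along a sequence of examples with $k\to\infty$, and hence $\ell\to\infty$. By \eqref{e.EL} and the definitions of $f$ and $h$,
\begin{equation}\label{e.wg}
\ab\,\nabla^*\nabla(w-g)=\lambda(\widetilde\eta-\eta-h)-\nabla^*f\quad\text{in }\Lambda .
\end{equation}
Let $z$ be the piecewise affine interpolation of $y\mapsto\ell^{-1}(w-g)(x_\cu+\ell y)$, minus its mean on the unit ball. By \eqref{e.wf}, the functions $z$ have bounded Dirichlet energy in $\R^2$. Along a subsequence, they converge weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$ to a function with finite energy.

Test \eqref{e.wg} against $\ell\,\varphi((x-x_\cu)/\ell)$, where $\varphi\in C_c^\infty(\R^2)$. By admissibility, this function is eventually supported in $\widehat\cu$. The first term on the right contributes at most $C_\varphi2^{-k}\ell^2$, by \eqref{e.event}. For the second, replace the gradient of the test function by its averages over the squares of $\D_{j-k}$. By \eqref{e.wf} and \eqref{e.weak}, this term contributes at most $C_{\varphi,\xi}2^{-k}\ell^2$. The limit of $z$ is therefore harmonic in $\R^2$. Having finite energy and mean zero on the unit ball, it vanishes. Since $g$ is affine with slope $\xi$ on $3\cu$, this contradicts the failure of (T2).

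\smallskip
\emph{Step 4: Conclusion.} Choose a finite set $\mathcal N\subseteq\R^2$ such that every $|\xi|\le1/\ep$ is within distance $\ep/10$ of $\mathcal N$, and let $k\ge\max_{\xi\in\mathcal N}k_0(\ep,\xi)$. By Step 3, an admissible square is $\ep$-good as soon as \eqref{e.event} holds for all $\xi\in\mathcal N$. Consider the fraction of $\Lambda$ which is not covered by such squares, averaged over $j\in\J$. By \eqref{e.pcu}, \eqref{e.fail} and the Cauchy--Schwarz inequality, its expectation is at most $C2^{-k/2}+o(1)$ as $L\to\infty$. Since $k$ can be taken arbitrarily large, the result follows from Markov's inequality.
\end{proof}

\subsection{Functions of bounded energy}

\begin{lemma}\label{l.reg}
Let $M\ge1$, let $R\ge C$ and let $\ep\le R^{-2}$. For $L$ large enough and $\eta\in\mathcal G_\ep$, the following holds. For every function $w$ vanishing outside $\Lambda$ with $\|\nabla w\|\le ML$, there are a scale $j\in\J$, a family $\Rg\subseteq\D_j$ of $\ep$-good squares and slopes $\xi_\cu\in\ep\Z^2$ such that:
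\begin{itemize}
\item the squares of $\Rg$ cover all but $CM^2R^{-2}L^2$ vertices of $\Lambda$;
\item for each $\cu\in\Rg$,
\begin{equation}\label{e.reg}
\nl{\nabla w}{3\cu}\le R,\qquad|\xi_\cu|\le CR\le1/\ep,\qquad\inf_{s\in\R}\nl{w-\xi_\cu\cdot x-s}{3\cu}\le C\ep\ell .
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
By \eqref{e.dor}, one of the at least $|\J|/2$ scales in the definition of $\mathcal G_\ep$ satisfies
\[
\sum_{\cu\in\D_j}|\cu|\,\beta_\cu(w)^2\le CM^2L^2/|\J|\le\ep^3L^2 .
\]
Let $\Rg$ consist of the $\ep$-good squares of this scale with $\beta_\cu(w)\le\ep$ and $\nl{\nabla w}{3\cu}\le R$. The first property follows from Chebyshev's inequality. Let $\xi_\cu$ be the slope of the best affine approximation of $w$ in $3\cu$, rounded to $\ep\Z^2$. It is bounded by $CR$ by the Poincar\'e inequality.
\end{proof}

\section{The scaling limit of the ground state}\label{s.ground}

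For any field $\eta$, let $Y(\eta):=L^{-2}\big(u^\eta-(\lambda/\ab)G\eta\big)\in\ell^2(\Lambda)$. By \eqref{e.lip} and the Poincar\'e inequality,
\begin{equation}\label{e.Ylip}
\|Y(\eta')-Y(\eta)\|\le CL^{-1}\|\eta'-\eta\|_{-1}\le C\|\eta'-\eta\| .
\end{equation}
We first show that $Y$ is insensitive to macroscopic changes of the field, and then that it is small.

\subsection{Linear response}

\begin{proposition}\label{p.lin}
For every $M\ge1$, the quantity $\sup_{\|h\|\le M}\|Y(\eta+h)-Y(\eta)\|$ tends to zero in probability.
\end{proposition}

\begin{proof}
Let $R$ be large, let $\ep:=R^{-2}$, and let $\eta\in\mathcal G_\ep$ and $\|h\|\le M$. Set $w:=u^{\eta+h}-u$ and $f:=\Xi^{\eta+h}-\Xi^\eta$, so that $\|\nabla w\|+\|f\|\le CML$. Apply Lemma~\ref{l.reg} to $w$.

For $\cu\in\Rg$, let $v$ be an $(\ep,\xi_\cu)$-tilt. By (T1), the function $u^{\eta+h}-v$ solves an equation $\nabla^*\a\nabla y=\lambda h$ in $3\cu$. By (T2) and \eqref{e.reg}, it is within distance $C\ep\ell$ of a constant in $\underline L^2(3\cu)$. Hence (T3) and \eqref{e.cacc} give
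\[
|(f)_\cu|\le\ep+C\nl{\nabla(u^{\eta+h}-v)}{\cu}\le C\ep+C\ell\nl{h}{3\cu}.
\]
The other squares of $\D_j$ which meet the support of $f$ have total volume at most $CM^2R^{-2}L^2$. Using the Cauchy--Schwarz inequality on both families, we obtain
\begin{equation}\label{e.fweak}
\sum_{\cu\in\D_j}|\cu|\,|(f)_\cu|\le CM^2R^{-1}L^2+CM\ell L .
\end{equation}
The function $y:=w-(\lambda/\ab)Gh=L^2(Y(\eta+h)-Y(\eta))$ vanishes outside $\Lambda$, satisfies $\|\nabla y\|\le CML$, and solves $\ab\,\nabla^*\nabla y=-\nabla^*f$ in $\Lambda$. Let $\varphi\in C_c^\infty((-1,1)^2)$ and $\varphi_L:=L\varphi(\cdot/L)$. Replacing $\nabla\varphi_L$ by its averages over the squares of $\D_j$ and using \eqref{e.fweak}, we find
\begin{equation}\label{e.ytest}
L^{-2}\Big|\sum\nabla y\cdot\nabla\varphi_L\Big|\le C_\varphi M^2\big(R^{-1}+e^{-\sqrt T/4}\big).
\end{equation}

We claim that, for every $\delta>0$, there is $R$ such that $\|y\|\le\delta L^2$ for all large $L$, all $\eta\in\mathcal G_{R^{-2}}$ and all $\|h\|\le M$. Otherwise, there is a sequence of counterexamples along which $R$ and $L$ tend to infinity and \eqref{e.ytest} holds. After rescaling and interpolation, the functions $y/L$ are bounded in $H^1_0((-1,1)^2)$. By \eqref{e.ytest}, every weak limit is harmonic, hence zero. Rellich's theorem gives $\|y\|/L^2\to0$, a contradiction. The claim and Proposition~\ref{p.good} complete the proof.
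\end{proof}

\subsection{Concentration}
We use two known results. The first is the spectral gap for random transpositions \cite{DS}: if $\pi$ is a uniform permutation of $n$ elements, then
\begin{equation}\label{e.DS}
\operatorname{Var}f(\pi)\le\frac1n\sum_{i,i'}\E\big|f(\pi\circ(i\,i'))-f(\pi)\big|^2 .
\end{equation}
This inequality tensorizes and extends to Hilbert-valued functions. The second follows from \cite[Theorem 1]{FG}: if $t_1\le\dots\le t_n$ and $t_1'\le\dots\le t_n'$ are two independent ordered samples from a law on $\R$ with finite third moment, then
\begin{equation}\label{e.FG}
\E\Big[\frac1n\sum_{i=1}^n(t_i-t_i')^2\Big]\le Cn^{-1/3}.
\end{equation}

\begin{proposition}\label{p.ground}
One has $\E\|Y(\eta)\|^2\to0$ as $L\to\infty$.
\end{proposition}

\begin{proof}
Fix a small $\delta>0$ and partition $\Lambda$ into rectangles $B$ with sides between $\delta L$ and $2\delta L$. Independently for each $B$, take two ordered samples $(t_i)$, $(t_i')$ of size $|B|$ from the law of $\eta(0)$ and two uniform bijections $\pi,\pi':B\to\{1,\dots,|B|\}$, all independent. For $z\in B$, set
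\[
\eta(z):=t_{\pi(z)},\qquad\eta'(z):=t'_{\pi'(z)},\qquad\eta''(z):=t'_{\pi(z)} .
\]
The fields $\eta$ and $\eta'$ are independent with law $\P$. Since $Y$ is odd and the field is symmetric, $\E Y(\eta)=0$, and therefore
\begin{equation}\label{e.split}
\E\|Y(\eta)\|^2=\tfrac12\E\|Y(\eta')-Y(\eta)\|^2\le\E\|Y(\eta')-Y(\eta'')\|^2+\E\|Y(\eta'')-Y(\eta)\|^2 .
\end{equation}

Given the samples, $\eta'$ and $\eta''$ are independent uniform arrangements of the same values. By \eqref{e.lip} and Lemma~\ref{l.green}, exchanging the values of a field $\eta'$ at two vertices $z,z'$ of the same rectangle changes $Y$ by at most $CL^{-1}\delta^\alpha|\eta'(z)-\eta'(z')|$ in norm. By \eqref{e.DS}, the first term on the right of \eqref{e.split} is at most $C\sum_B|B|L^{-2}\delta^{2\alpha}\le C\delta^{2\alpha}$.

For the second term, write $\eta''-\eta=h+\rho$, where $h$ is obtained by averaging $\eta''-\eta$ over the rectangles. Given the samples, the restrictions of $\rho$ to the rectangles are independent, exchangeable and of sum zero. The conditional covariance matrix on $B$ is thus at most $2|B|^{-1}\sum_i(t_i-t_i')^2$ times the identity. By \eqref{e.FG},
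\[
\E\|\rho\|_{-1}^2\le C(\delta L)^{-2/3}\sum_{z\in\Lambda}G(z,z)=o(L^2),
\]
so that $\E\|Y(\eta'')-Y(\eta+h)\|^2\to0$ by \eqref{e.Ylip}. Finally, $\|h\|^2=\sum_B|B|^{-1}(\sum_i(t_i'-t_i))^2$, and (A3) gives $\E\|h\|^4\le C_\delta$. Proposition~\ref{p.lin} then shows that $\|Y(\eta+h)-Y(\eta)\|\to0$ in probability. By \eqref{e.Ylip}, this variable is bounded in $L^4$, so it tends to zero in $L^2$. Thus $\limsup_L\E\|Y(\eta)\|^2\le C\delta^{2\alpha}$, and $\delta$ is arbitrary.
\end{proof}

\section{The scaling limit of the random surface}\label{s.proofs}

\subsection{Comparison with the ground state}
Let $\psi:=\phi-u$, and recall that $\mu_L^\eta$ has density $e^{-\En^u_{E_L}}/Z$ for a constant $Z$. Restricting to $\fl\phi=\fl u$ gives $Z\ge e^{-CL^2}$. By \eqref{e.b1} and \eqref{e.forest}, it follows that $\langle\exp(\frac{c_-}4\|\nabla\psi\|^2)\rangle_{\mu_L^\eta}\le e^{CL^2}$. Hence there is a constant $M\le C$ such that, for every $\eta$,
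\begin{equation}\label{e.apriori}
\mu_L^\eta\big(\|\nabla\psi\|>ML\big)\le e^{-L^2}\qquad\text{and}\qquad\langle\|\psi\|^4\rangle_{\mu_L^\eta}\le CL^4\langle\|\nabla\psi\|^4\rangle_{\mu_L^\eta}\le CL^8 .
\end{equation}

\begin{proposition}\label{p.thermal}
For every $\tau\in(0,1]$, there is $\ep>0$ such that, for $L$ large enough and $\eta\in\mathcal G_\ep$,
\[
\mu_L^\eta\big(\|\psi\|\ge\tau L^2\big)\le e^{-c\tau^2L^2}.
\]
\end{proposition}

\begin{proof}
We choose $R$ large depending on $\tau$, and then $\ep\le R^{-2}$ small depending on $R$. For each $\ep$-good square $\cu$ and each $\xi\in\ep\Z^2$ with $|\xi|\le1/\ep$, we fix an $(\ep,\xi)$-tilt $v_{\cu,\xi}$.

\smallskip
\emph{Step 1: A large deviation produces many slopes.} Consider a surface with $\|\nabla\psi\|\le ML$ and $\|\psi\|\ge\tau L^2$, and let $j$, $\Rg$ and $(\xi_\cu)$ be given by Lemma~\ref{l.reg} for $w=\psi$. We apply the Poincar\'e inequality in each square, and the two-dimensional Sobolev inequality $\|f\|_{\ell^2}\le C\|\nabla f\|_{\ell^1}$ to the function $\cu\mapsto(\psi)_\cu$ on the lattice $\D_j$. This gives
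\[
\|\psi\|\le C\ell L+C\ell\sum_{\cu\sim\cu'}\big|(\psi)_\cu-(\psi)_{\cu'}\big| ,
\]
where the sum is over adjacent squares. Each term is at most $C\ell\nl{\nabla\psi}{3\cu}$, and it is at most $C\ell(|\xi_\cu|+\ep)$ if $\cu\in\Rg$. The squares outside $\Rg$ which contribute have total volume at most $CR^{-2}L^2$. By the Cauchy--Schwarz inequality,
\[
\tau L^2\le C\sum_{\cu\in\Rg}|\cu|\,|\xi_\cu|+CR^{-1}L^2+o(L^2).
\]
If $R\ge C/\tau$, a second application of this inequality shows that
\begin{equation}\label{e.slopes}
\sum_{\cu\in\Rg}|\cu|\,|\xi_\cu|^2\ge c\tau^2L^2 .
\end{equation}
For $\cu\in\Rg$, let $n_\cu$ be the integer part of $(\phi-v_{\cu,\xi_\cu})_\cu$, and let $v_\cu:=v_{\cu,\xi_\cu}+n_\cu$. This is again a tilt. By (T2) and \eqref{e.reg},
\begin{equation}\label{e.close}
\sum_{E(\cu)}|\nabla(\phi-u)|^2\le9R^2|\cu|\qquad\text{and}\qquad\nl{\phi-v_\cu}{\cu}\le C\ep\ell\qquad\text{for all }\cu\in\Rg .
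\end{equation}
Since $|(\psi)_\cu|\le\|\psi\|\le CL^2$, each $n_\cu$ takes at most $CL^2$ values once $\cu$ and $\xi_\cu$ are given. There are at most $Ce^{3\sqrt T/2}$ squares at each scale of $\J$. The number of possible data $(j,\Rg,(\xi_\cu),(n_\cu))$ is therefore $e^{o(L^2)}$.

\smallskip
\emph{Step 2: The probability of given data.} Fix such data, and let $\mathcal A$ be the set of surfaces satisfying \eqref{e.close}. There are at most $CR^{-2}L^2$ vertices of $\Lambda$ outside the squares of $\Rg$, and at most $CR^{-2}L^2$ edges of $E_L$ outside $\bigcup_{\cu\in\Rg}E(\cu)$. We first integrate over these vertices, using \eqref{e.forest}. We then apply Lemma~\ref{l.glue} in each square of $\Rg$, with $CR$ in place of $M$ and with $\delta=R^{-2}$. Its hypotheses follow from (T1) and \eqref{e.close} if $\ep$ is small enough. By (T2) and the Poincar\'e inequality in $\frac12\cu$,
\[
\sum_{E(\frac12\cu)}|\nabla(v_\cu-u)|^2\ge|\cu|\big(c|\xi_\cu|^2-C\ep^2\big).
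\]
Using also (T4), we obtain
\[
\int_{\mathcal A}e^{-\En^u_{E_L}(\phi)}\prod_{x\in\Lambda}d\phi(x)\le\exp\Big(CR^{-2}L^2-\sum_{\cu\in\Rg}|\cu|\big(\Phi_\cu(u)+c|\xi_\cu|^2\big)\Big).
\]
To bound $Z$ from below, we impose $\fl\phi=\fl u$ outside the squares of $\Rg$ and on their boundaries. The integral then factorizes, up to the energy of the remaining edges, and
\[
Z\ge\exp\Big(-CR^{-2}L^2-\sum_{\cu\in\Rg}|\cu|\,\Phi_\cu(u)\Big).
\]
The free energies cancel in the ratio. By \eqref{e.slopes}, we obtain $\mu_L^\eta(\mathcal A)\le\exp(CR^{-2}L^2-c\tau^2L^2)$. We choose $R=C/\tau$ with $C$ large, sum over the data, and add the first probability in \eqref{e.apriori}.
\end{proof}

\subsection{Proof of Theorem~\ref{t.main}}
We have $\phi-(\lambda/\ab)G\eta=\psi+L^2Y(\eta)$. The estimate \eqref{e.conc} thus follows from Propositions~\ref{p.good}, \ref{p.ground} and~\ref{p.thermal}, the last being applied with $\tau/2$.

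By Propositions~\ref{p.good} and~\ref{p.thermal}, the variable $L^{-2}\|\psi\|$ tends to zero in probability under the annealed measure. It is bounded in $L^4$ by \eqref{e.apriori}, so it tends to zero in $L^2$. Together with Proposition~\ref{p.ground}, this proves \eqref{e.main}.

For the last assertion, it remains to recall why $L^{-1}G\eta(\fl{L\,\cdot})$ converges in law to $\mathfrak h$. The eigenfunctions of the discrete Dirichlet Laplacian are the functions $\mathsf e_m$ sampled on the lattice. The eigenvalue of index $m$ is asymptotic to $\pi^2|m|^2/(4L^2)$ and is at least $c|m|^2/L^2$. The coefficients of $\eta$ in this basis are uncorrelated with unit variance, and any finite family of them converges to independent Gaussian variables by Lindeberg's theorem. The modes $|m|>K$ contribute at most $CK^{-2}$ to the expected squared norm, uniformly in $L$. \qed

\subsection{Proof of Theorem~\ref{t.stiff}}
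Suppose that $T_i\to\infty$ and that $V(\sqrt{T_i}\,t)/T_i\to at^2/2$ for every $t$. The functions
\[
\sigma_i(t,p):=T_i^{-1}\sigma(T_it,\sqrt{T_i}\,p)
\]
solve the equation in \eqref{e.flow} and satisfy \eqref{e.deriv} uniformly in $i$. Every subsequential limit is a solution with initial condition $a|p|^2/2$. By uniqueness, it equals $a|p|^2/2-\lambda^2t/(4\pi a)$. Since the derivatives also converge for $t>0$, we obtain $D^2\sigma(T_i,0)=D^2\sigma_i(1,0)\to aI$. With Theorem~\ref{t.main}, this proves the first assertion.

For the second potential, $V''(\sqrt T\,t)-V''(\sqrt T)\to0$ as $T\to\infty$ for every $t\ne0$. The previous argument thus applies along every sequence for which $V''(\sqrt{T_i})$ converges, with $a$ equal to its limit. Hence $\ab_L-V''(\sqrt{\ln L})\to0$. The set of limit points of $V''(\sqrt{\ln L})$ is $[1,3]$, and we conclude by Theorem~\ref{t.main}. \qed

\appendix

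\section{The Monge--Amp\`ere flow}\label{a.flow}

We prove Proposition~\ref{p.flow} using two results of the Evans--Krylov theory, for which we refer to \cite[Chapters 5 and 6]{Kr}. Let $\widetilde F$ be a concave, uniformly elliptic function on symmetric matrices.
\begin{itemize}
\item If the initial condition $\sigma_0$ has bounded derivatives of all orders at least two, the Cauchy problem for $\partial_t\sigma=\widetilde F(D^2\sigma)$ has a solution such that $\sigma-\sigma_0$ belongs to $C^{1+\alpha/2,2+\alpha}([0,t_0]\times\R^2)$ for every $t_0$, for some $\alpha>0$.
\item The interior $C^{1+\alpha/2,2+\alpha}$ norms of a solution in a cylinder are bounded in terms of its supremum and of $|\widetilde F(0)|$.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{p.flow}]
Let $\mathcal K:=\{A:\frac12c_-I\le A\le2c_+I\}$, and let $\widetilde F$ be the infimum of the tangent planes of $F$ at the points of $\mathcal K$. By \eqref{e.F}, it is concave, uniformly elliptic and equal to $F$ on $\mathcal K$. Suppose first that $V$ has been mollified, and let $\sigma$ be the solution given by the first result.

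As long as $D^2\sigma$ stays in the interior of $\mathcal K$, the function $\sigma$ solves \eqref{e.flow} and is smooth by Schauder's estimates. Since $F$ is concave, the second derivative of $\sigma$ in any fixed direction is a bounded subsolution of the linearized equation. The maximum principle gives $D^2\sigma\le c_+I$. The Legendre transform $\sigma^*$ of $\sigma$ in the variable $p$ solves
\[
\partial_t\sigma^*=\frac{\lambda^2}{4\pi}\sqrt{\det D^2\sigma^*},
\]
whose right-hand side is also elliptic and concave. The same argument gives $D^2\sigma^*\le c_-^{-1}I$, that is, $D^2\sigma\ge c_-I$. As $D^2\sigma$ is uniformly continuous on each strip, it never reaches the boundary of $\mathcal K$. These bounds therefore hold for all times, and they imply $|\partial_t\sigma|\le C$.

After subtracting an affine function of $p$, the solution is bounded by $C$ on any cylinder of unit size around a point $(1,p)$. The second result and Schauder's estimates give \eqref{e.deriv} at $t=1$. The case of general $t$ follows, since the equation and the bounds on $D^2\sigma$ are invariant under $\sigma\mapsto t^{-1}\sigma(t\,\cdot,\sqrt t\,\cdot)$. All these estimates are uniform in the mollification, which can thus be removed by compactness.

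Finally, the difference of two solutions with the same initial condition is bounded by $Ct$ and solves a linear parabolic equation with bounded, uniformly elliptic coefficients. It vanishes by the maximum principle.
\end{proof}

\section{Continuity of the Green's function}\label{a.green}

\begin{proof}[Proof of Lemma~\ref{l.green}]
We use Widman's hole-filling argument \cite{Wid}. By duality, it is enough to prove that $|g(z)-g(z')|\le CL(|z-z'|/L)^\alpha$ when $g=G_\a f$ and $\|f\|\le1$. We extend $g$ by zero and note that $\|\nabla g\|\le CL$.

Fix $z\in\Z^2$ and set $\mathcal I(r):=\sum_{E(z+\Lambda_r)}|\nabla g|^2$ for integers $r\ge1$. Let $S:=(z+\Lambda_{4r})\setminus(z+\Lambda_r)$. If $z+\Lambda_{2r}\subseteq\Lambda$, let $s:=(g)_S$. Otherwise let $s:=0$; in that case $g$ vanishes on a fixed fraction of $S$. In both cases, the Poincar\'e inequality gives
\[
\sum_S(g-s)^2\le Cr^2\big(\mathcal I(4r)-\mathcal I(r)\big),\qquad\sum_{z+\Lambda_{4r}}(g-s)^2\le Cr^2\,\mathcal I(4r).
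\]
Test the equation with $\chi(g-s)$, where $\chi$ equals one on $z+\Lambda_{r+1}$, is supported in $z+\Lambda_{2r}$, and satisfies $|\nabla\chi|\le C/r$. This yields
\[
\mathcal I(r)\le C\big(\mathcal I(4r)-\mathcal I(r)\big)+Cr\,\mathcal I(4r)^{1/2},
\]
and hence $\mathcal I(r)\le\theta\,\mathcal I(4r)+Cr^2$ for a constant $\theta<1$. By iteration, $\mathcal I(r)\le CL^2(r/L)^{2\alpha}$ for some $\alpha>0$, uniformly in $z$. In two dimensions, the Poincar\'e inequality bounds $|(g)_{z+\Lambda_r}-(g)_{z+\Lambda_{2r}}|$ by $C\,\mathcal I(2r)^{1/2}$. Summing over the dyadic values of $r$ up to $2|z-z'|$, around both $z$ and $z'$, completes the proof.
\end{proof}

\small
\begin{thebibliography}{99}

\bibitem{AW} M.~Aizenman and J.~Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130, 1990.

\bibitem{AGGT} V.~Armegioiu, M.~Goldman, F.~Grotto and D.~Trevisan. Exact asymptotics for the 2D Euclidean random matching problem. arXiv:2609.08717, 2026.

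\bibitem{AFK} S.~Armstrong, S.~Ferguson and T.~Kuusi. Homogenization, linearization, and large-scale regularity for nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.} 74, 2021.

\bibitem{AS} S.~Armstrong and C.~Smart. Quantitative stochastic homogenization of convex integral functionals. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49, 2016.

\bibitem{BPR} R.~Bauerschmidt, J.~Park and P.-F.~Rodriguez. The Discrete Gaussian model, II. Infinite-volume scaling limit at high temperature. \emph{Ann. Probab.} 52, 2024.

\bibitem{BK} M.~Biskup and R.~Koteck\'y. Phase coexistence of gradient Gibbs states. \emph{Probab. Theory Related Fields} 139, 2007.

\bibitem{BS} M.~Biskup and H.~Spohn. Scaling limit for a class of gradient fields with nonconvex potentials. \emph{Ann. Probab.} 39, 2011.

\bibitem{BCS} S.~Buchholz, C.~Cotar and F.~Schweiger. Gradient Gibbs measures with non-convex potentials and the universality class of the Gaussian free field. arXiv:2608.14526, 2026.

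\bibitem{CDFL} C.~Chalhoub, P.~Dario, C.~Faipeur and A.~Le~Ny. Delocalisation and scaling limit for the disordered long-range Discrete Gaussian Chain. arXiv:2609.18786, 2026.

\bibitem{CMOW} G.~Chatzigeorgiou, P.~Morfe, F.~Otto and L.~Wang. The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off. arXiv:2212.14244, 2022.

\bibitem{CK12} C.~Cotar and C.~K\"ulske. Existence of random gradient states. \emph{Ann. Appl. Probab.} 22, 2012.

\bibitem{CK15} C.~Cotar and C.~K\"ulske. Uniqueness of gradient Gibbs measures with disorder. \emph{Probab. Theory Related Fields} 162, 2015.

\bibitem{DM} G.~Dal~Maso and L.~Modica. Nonlinear stochastic homogenization and ergodic theory. \emph{J. Reine Angew. Math.} 368, 1986.

\bibitem{D} P.~Dario. Convergence to the thermodynamic limit for random-field random surfaces. \emph{Ann. Appl. Probab.} 33, 2023.

\bibitem{DHP} P.~Dario, M.~Harel and R.~Peled. Random-field random surfaces. \emph{Probab. Theory Related Fields} 186, 2023.

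\bibitem{DS} P.~Diaconis and M.~Shahshahani. Generating a random permutation with random transpositions. \emph{Z. Wahrsch. Verw. Gebiete} 57, 1981.

\bibitem{Dor} J.~R.~Dorronsoro. A characterization of potential spaces. \emph{Proc. Amer. Math. Soc.} 95, 1985.

\bibitem{DGO} M.~Duerinckx, A.~Gloria and F.~Otto. The structure of fluctuations in stochastic homogenization. \emph{Comm. Math. Phys.} 377, 2020.

\bibitem{DG} A.~Dunlap and Y.~Gu. A forward-backward SDE from the 2D nonlinear stochastic heat equation. \emph{Ann. Probab.} 50, 2022.

\bibitem{EK} A.~van~Enter and C.~K\"ulske. Nonexistence of random gradient Gibbs measures in continuous interface models in $d=2$. \emph{Ann. Appl. Probab.} 18, 2008.

\bibitem{FG} N.~Fournier and A.~Guillin. On the rate of convergence in Wasserstein distance of the empirical measure. \emph{Probab. Theory Related Fields} 162, 2015.

\bibitem{FS} J.~Fr\"ohlich and T.~Spencer. The Kosterlitz--Thouless transition in two-dimensional abelian spin systems and the Coulomb gas. \emph{Comm. Math. Phys.} 81, 1981.

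\bibitem{GOS} G.~Giacomin, S.~Olla and H.~Spohn. Equilibrium fluctuations for $\nabla\varphi$ interface model. \emph{Ann. Probab.} 29, 2001.

\bibitem{IM} Y.~Imry and S.-K.~Ma. Random-field instability of the ordered state of continuous symmetry. \emph{Phys. Rev. Lett.} 35, 1975.

\bibitem{Kr} N.~V.~Krylov. \emph{Nonlinear elliptic and parabolic equations of the second order.} Reidel, 1987.

\bibitem{NS} A.~Naddaf and T.~Spencer. On homogenization and scaling limit of some gradient perturbations of a massless free field. \emph{Comm. Math. Phys.} 183, 1997.

\bibitem{Rio} E.~Rio. Upper bounds for minimal distances in the central limit theorem. \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 45, 2009.

\bibitem{Wid} K.-O.~Widman. H\"older continuity of solutions of elliptic systems. \emph{Manuscripta Math.} 5, 1971.

\end{thebibliography}

\end{document}
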